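\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{mdframed,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{result}{Result}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dist}{\operatorname{dist}}

\title{$(\Delta+1)$ Vertex Coloring in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm colors an $n$-vertex graph of maximum degree $\Delta$ with $\Delta+1$ colors, but it has to remember the colors it has assigned. The parallel algorithms of the 1980s bring the memory down to $O(\log^2 n)$ bits, and to our knowledge no better bound has been given for general graphs. Is \emph{logarithmic} space enough?

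We prove that it is. We give deterministic algorithms with $O(\log n)$ bits of work space for:
\begin{itemize}
\item $(\Delta+1)$ vertex coloring, and hence $(2\Delta-1)$ edge coloring, of arbitrary graphs;
\item $(\deg+1)$ list coloring of graphs of polylogarithmic maximum degree.
\end{itemize}

The first algorithm is built on palette sparsification, introduced by Assadi, Chen, and Khanna for sublinear algorithms. Once every vertex is restricted to a few colors, it competes with only polylogarithmically many neighbors, so a recursive call to a neighbor costs $O(\log\log n)$ bits instead of $\Theta(\log n)$. We show how to find suitable restrictions from seeds of $O(\log n)$ bits, and how to color any graph by making a constant number of them.
\end{abstract}

\tableofcontents

\section{Introduction}

Every graph of maximum degree $\Delta$ has a proper coloring with $\Delta+1$ colors. Finding one is among the basic symmetry-breaking problems, and it is a standard test of how far an apparently sequential task can be parallelized or compressed.

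This paper concerns its \emph{space complexity}. The graph is on a read-only tape, the coloring is written to a write-only tape, and only the work tape is charged. The problem reduces to maximal independent set, which is in $\mathsf{NC}$~\cite{KW85,Luby86,ABI86}. Luby's deterministic algorithm has $O(\log n)$ rounds, each computable in logarithmic space, and composing them takes $O(\log^2 n)$ bits. For constant $\Delta$, logarithmic space follows from Linial's algorithm~\cite{Linial92}. For general graphs we know of no improvement on $O(\log^2 n)$ in the forty years since, which leaves the following question.
\begin{quote}
\emph{Can a $(\Delta+1)$ coloring of an arbitrary graph be computed in \textbf{deterministic logarithmic space}?}
\end{quote}
We show that the answer is yes.

\subsection{Our Contributions}

\emph{A Logspace Algorithm for $(\Delta+1)$ Coloring.} Our main result is the following.

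\begin{mdframed}
\begin{result}\label{res:main}
A deterministic algorithm with $O(\log n)$ bits of work space computes a proper $(\Delta+1)$ coloring of any $n$-vertex graph of maximum degree $\Delta$.
\end{result}
\end{mdframed}

The algorithm is uniform and relies on no hardness assumption. Running it on the line graph gives a $(2\Delta-1)$ edge coloring in logarithmic space. Thus two of the four classical symmetry-breaking problems are solvable in logarithmic space. Our method does not settle the other two, maximal independent set and maximal matching.

\smallskip
\emph{Deterministic Palette Sparsification.} Assadi, Chen, and Khanna~\cite{ACK19} proved that a graph stays $(\Delta+1)$-colorable, with high probability, when each vertex keeps only $O(\log n)$ random colors. Only edges whose endpoints share a color then matter, and these form a graph of polylogarithmic degree. We cannot store the random lists, and the proof in~\cite{ACK19} colors from them sequentially. We therefore prove a deterministic version, for instances with some spare colors.

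\begin{result}[Informal; see Theorem~\ref{thm:sparsify}]\label{res:sparsify}
Suppose that all degrees are at most $\Delta$ and that each list exceeds the degree of its vertex by $\Delta/\log^{10} n$. Then the instance can be colored in logarithmic space, by two successive restrictions of the lists to polylogarithmic size.
\end{result}

The formal statement also allows different vertices to have very different degrees, which is what we need in the dense parts of a graph.

\smallskip
\emph{List Coloring in Low Degree.} The sparsified instances are solved by the next result.

\begin{result}\label{res:low}
For every constant $c$, the $(\deg+1)$ list coloring problem on graphs of maximum degree at most $\log^c n$ can be solved in deterministic logarithmic space.
\end{result}

\paragraph{Perspective: Sparsification as Short Addresses.} In~\cite{ACK19}, the conflict graph is useful because it is small enough to be stored. Here we can store neither the graph nor any sizable part of it. What helps is that a neighbor in the conflict graph has a short \emph{address}. A recursion of depth nearly $\log n$ on that graph fits in the space of a constant number of vertex identifiers.

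\subsection{Our Techniques}

Logspace algorithms can be composed a constant number of times, and they can try all seeds of $O(\log n)$ bits. So we want a constant number of stages, each succeeding at \emph{every} vertex for some short seed. There are three obstacles.

The first is the seed length. Sparsifying lists resembles throwing $\Delta$ balls into bins of polylogarithmic expected load. The generators of~\cite{CRSW13,GKM15} bound all loads with high probability, but their seeds exceed $\log n$ by a factor of $\log\log n$ or more. We avoid asking for this guarantee. We split the vertices and the colors into $\Delta^{0.01}$ groups, and give each group a weak hash function of its own. Some vertices then fail, but the failures in a neighborhood are a sum over groups, and this sum is concentrated even under a short seed. The failed vertices have far more colors than failed neighbors, and an expander walk finishes them.

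The second is that a clique has no spare colors. We use a sparse--dense decomposition, as in~\cite{Reed98,HSS16,ACK19}, and three tools from distributed coloring: slack generation~\cite{MR97,EPS15}, synchronized color trials~\cite{HKMT21}, and put-aside sets~\cite{HKNT22}. We arrange them so that every quantity that has to concentrate is polynomially large in $\Delta$. Our put-aside sets are therefore large, and we color them by an explicit matching argument.

The third is that random partitioning, as used in~\cite{CFGUZ19,CDP20}, stops working near degree $\log n$. A deterministic algorithm with a number of rounds linear in the degree is just too slow there. We close this gap with a version of the sublinear-round algorithms of Barenboim~\cite{Bar16} and Barenboim, Elkin, and Goldenberg~\cite{BEG18}, adapted to arbitrary lists and to very small local memory.

\subsection{Recent Related Work}

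Palette sparsification has been extended to $(\deg+1)$ lists~\cite{HKNT22}, to distributed networks~\cite{FGHKN24}, and to streaming with fewer than $\Delta$ colors~\cite{FH26}. These algorithms are randomized. Deterministic coloring has been studied in multi-pass streams~\cite{ACS22,ACGS23,CCZ26} and in the congested clique~\cite{CDP20}, where about $n$ words of memory are available. Fast randomized distributed algorithms~\cite{CLP18,HKNT22} use many more than $O(\log n)$ random bits in total. Pseudorandom color samples were used to save bandwidth in~\cite{HN21}. The deterministic distributed algorithms of~\cite{FHK16,GK21} take too many rounds for a direct simulation, which costs $\log\Delta$ bits per round.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Logarithms are in base two, and $\lambda:=\lceil\log n\rceil$. We assume that $n$ exceeds a large constant, and we do not optimize constants. We write $N(v)$ and $N[v]$ for open and closed neighborhoods. All graphs have at most $n$ vertices, and colors are integers of $O(\lambda)$ bits.

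To \emph{compute} an object means to do so deterministically in $O(\lambda)$ space. We use two standard facts without further comment. A constant number of such computations can be composed. Also, if a property can be checked in $O(\lambda)$ space and holds for some seed of $O(\lambda)$ bits, then such a seed can be computed.

A \emph{list instance} $(H,L)$ is a graph with lists satisfying $|L(v)|>\deg_H(v)$. The \emph{slack} of $v$ is $|L(v)|-\deg_H(v)$. Suppose some vertices have been properly colored, and $U$ is a set of uncolored vertices. The instance \emph{induced by $U$} is $H[U]$, with the colors of its colored neighbors deleted from each list. The slack of $v$ in this instance is at least its previous slack plus its number of uncolored neighbors outside $U$.

\subsection{Concentration from Short Seeds}

We use three published results.

\begin{proposition}[\cite{NN93,AGHP92}]\label{prop:gen}
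For every constant $c$, one can compute $n^c$ bits from a seed of $O(\lambda)$ bits so that, for a uniform seed, any $c\lambda$ of them are within statistical distance $n^{-c}$ of uniform.
\end{proposition}

\begin{proposition}[Expander walks~\cite{AKS87}; see~\cite{HLW06}]\label{prop:walk}
For $r,t=O(\lambda)$, one can compute strings $\sigma_1,\dots,\sigma_t\in\{0,1\}^r$ from a seed of $O(\lambda)$ bits with the following property. For any sets $S_1,\dots,S_t\subseteq\{0,1\}^r$ of density at most $1/2$, we have $\Pr[\forall j:\sigma_j\in S_j]\le(3/4)^{t-1}$.
\end{proposition}

\begin{proposition}[\cite{KV00}]\label{prop:kv}
Let $Y$ be a multilinear polynomial of degree at most $3$, with nonnegative coefficients, in $m$ independent Bernoulli variables. Let $E'$ be the largest expectation of a partial derivative of $Y$ of order at least one. For an absolute constant $a$ and all $\xi>1$,
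\[
\Pr\Big[|Y-\E Y|>a\,\xi^3\sqrt{E'\max(E',\E Y)}\Big]\le a\,m^2e^{-\xi}.
\]
\end{proposition}

The moment method carries tail bounds over to the generator of Proposition~\ref{prop:gen}, at the price of a small polynomial factor. Expectations below refer to truly uniform bits.

\begin{lemma}\label{lem:conc}
Let $c$ be a constant and $\lambda\le D\le n$. Let $Y$ be a sum of at most $D^c$ terms, each lying in $[0,D^c]$ and depending on at most $c\log D$ bits. If the bits come from Proposition~\ref{prop:gen} with a large enough constant, then each of the following holds with probability at least $1-n^{-c}$.
\begin{enumerate}[label=(\alph*)]
\item If there are at most $m$ terms, they lie in $[0,b]$ with $b\ge1$, and they depend on disjoint sets of bits, then $|Y-\E Y|\le b\sqrt{m\lambda}\,D^{0.001}$.
\item If $D\ge\lambda^{10^4}$ and the terms are the monomials of a polynomial as in Proposition~\ref{prop:kv} with $E'=O(1)$, then $|Y-\E Y|\le\sqrt{1+\E Y}\,D^{0.002}$.
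\end{enumerate}
\end{lemma}
\begin{proof}
Under uniform bits, $|Y-\E Y|>t$ has probability $n^{-\omega(1)}$ for a suitable $t\ge1$. In (a), Hoeffding's inequality gives $t=b\sqrt{m\lambda\log\lambda}$. In (b), Proposition~\ref{prop:kv} with $\xi=\lambda^2$ gives $t=O(\lambda^6)\sqrt{1+\E Y}$.

Let $k$ be the least even integer with $D^{k/2000}\ge3n^c$. Then $D^k=n^{O(1)}$, so the $k$-th moment of $Y-\E Y$ under uniform bits is at most $t^k+1$. Expanding $(Y-\E Y)^k$ gives $n^{O(1)}$ products, each of absolute value $n^{O(1)}$ and depending on $O(\lambda)$ bits. Hence the generator changes this moment by at most $1$. By Markov's inequality, $|Y-\E Y|>tD^{1/2000}$ has probability at most $3D^{-k/2000}\le n^{-c}$. Both bounds follow.
\end{proof}

\paragraph{Names and short hashes.} In a graph of maximum degree $D$, give vertex $v$ the \emph{name} $(p,v\bmod p)$, where $p$ is the least prime dividing none of the differences $v-u$ with $u\in N(v)$. These differences have at most $D\lambda$ prime factors in total. So there are $(D\lambda)^{O(1)}$ possible names, and neighbors have different names.

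When $\Delta\ge\lambda$, we apply this to the third power of a graph of maximum degree $\Delta$. We also give the colors in $[\Delta+1]$ names of their own. A \emph{short hash} is a random polynomial of degree at most two over $\F_{2^m}$, evaluated on names, where $m=O(\log\Delta)$ and $2^m>2\Delta$. Its seed has $O(\log\Delta)$ bits. Its values are $3$-wise independent on the colors together with any set of vertices of pairwise distance at most three. Reduced modulo a number $m'\le2^m$, a value takes each residue with probability at most $2/m'$.

The next lemma turns a small failure probability per vertex into a guarantee for all neighborhoods at once. Let $P$ be the power of two in $[\Delta^{0.01},2\Delta^{0.01})$, and let $\delta:=\Delta^{-0.03}$.

\begin{lemma}[Groups]\label{lem:groups}
Let $\lambda^{10^4}\le\Delta\le n$. We are given $n^{O(1)}$ pairs $(A,s)$, where $A$ is a set of vertices or of colors, $\Delta^{0.1}\le s\le2\Delta$, and $|A|\le3s$.
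\begin{enumerate}[label=(\alph*)]
\item One can compute a partition of the vertices and colors into $P$ \emph{groups} such that every given $A$ has $(|A|\pm\delta s)/P$ elements in every group.
\item Fix this partition. Suppose that each group runs a logspace experiment, driven only by its own seed of $O(\log\Delta)$ bits, in which some of its vertices \emph{fail}. Suppose that, for some of the given sets $A$, every vertex of $A$ fails with probability at most a given $p_A$. One can compute seeds for which each such $A$ contains at most $p_A|A|+s\Delta^{-0.003}$ failed vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assign uniform group labels. By Lemma~\ref{lem:conc}(a) with $D=\Delta$, each count deviates by at most $\sqrt{3s\lambda}\,\Delta^{0.001}\le\delta s/P$.

For (b), draw the $P$ seeds from the generator. The number of failed vertices in $A$ is a sum of $P$ terms in $[0,4s/P]$, which depend on disjoint bits. By Lemma~\ref{lem:conc}(a), it exceeds its expectation by at most $4s\sqrt{\lambda/P}\,\Delta^{0.001}\le s\Delta^{-0.003}$. In both parts, a union bound shows that a good seed exists.
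\end{proof}

\subsection{A Sparse--Dense Decomposition}\label{sec:decomp}

Let $G$ be $\Delta$-regular with $\Delta\ge\lambda^{10^4}$, and put $K:=\lambda^{10}$. Define
\[
\dist(u,v):=|N[u]\setminus N[v]|,\qquad \zeta(v):=\frac1\Delta\sum_{u\in N(v)}\dist(u,v).
\]
By regularity, $\dist(u,v)$ is half the size of the symmetric difference of $N[u]$ and $N[v]$. So it is symmetric and satisfies the triangle inequality. The set $N(v)$ spans exactly $\Delta\zeta(v)/2$ non-edges. We call $v$ \emph{dense} if $\zeta(v)\le\Delta/K$. The following form of the decomposition needs only counting.

\begin{lemma}\label{lem:decomp}
One can compute disjoint vertex sets, called \emph{cores}, and for each core $C$ a dense \emph{leader} $w$ with $C\subseteq N(w)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $|C|\ge0.9\Delta$, and every dense vertex has at least $0.8\Delta$ neighbors in some core;
\item every $u\in C$ has $\dist(u,w)\le10\zeta(w)$ and $\zeta(u)\ge\zeta(w)$;
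\item every $u\in C$ has at most $13\zeta(w)$ neighbors in other cores.
\end{enumerate}
\end{lemma}
\begin{proof}
For dense $v$, let $C_v:=\{u\in N(v):\dist(u,v)\le10\zeta(v)\}$. By Markov's inequality, $|C_v|\ge0.9\Delta$. If $u,v$ are dense and $\dist(u,v)\le\Delta/2$, then $C_u$ and $C_v$ intersect, and so in fact $\dist(u,v)\le20\Delta/K$. Hence ``$\dist\le\Delta/2$'' is an equivalence relation on dense vertices. In each class, let the leader $w$ minimize $\zeta$, breaking ties by index, and take $C_w$ as a core. Distinct leaders have $\dist>\Delta/2$, so the cores are disjoint and contain no leader.

A dense vertex $v$ in the class of $w$ satisfies $|C_w\setminus N[v]|\le20\Delta/K$, which gives (a). A vertex of $C_w$ is either not dense or in the class of $w$, which gives (b).

Finally, a vertex $x$ of another core has $\dist(x,w)\ge\Delta/3$. By the definition of $\zeta(w)$, at most $3\zeta(w)$ such vertices lie in $N[w]$. A vertex $u\in C_w$ has at most $10\zeta(w)$ neighbors outside $N[w]$, which gives (c).
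\end{proof}

\section{The Deterministic Palette-Sparsification Theorem}\label{sec:sparsify}

This section proves the formal version of Result~\ref{res:sparsify}.

\begin{theorem}\label{thm:sparsify}
Let $\lambda^{10^4}\le\Delta\le n$ and $\lambda^{-11}\le\gamma\le1$. Let $(H,L)$ be a list instance with maximum degree at most $\Delta$ and colors in $[\Delta+1]$. Suppose each vertex $v$ is given a \emph{scale} $d_v$, a power of two in $[\Delta^{0.1},2\Delta]$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\deg(v)\le d_v$;
\item the slack of $v$ is at least $\gamma d_v$;
\item at most $(\gamma/\lambda)^9d_v$ neighbors of $v$ have a scale other than $d_v$.
\end{enumerate}
Then a proper coloring from the lists can be computed in $O(\log n)$ space.
\end{theorem}

We will apply the following theorem, which is Result~\ref{res:low}, to the sparsified instance. Its proof does not depend on the rest of this section, and we defer it to Section~\ref{sec:low}.

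\begin{theorem}\label{thm:low}
For every constant $c$, a proper coloring of any list instance of maximum degree at most $\lambda^c$ can be computed in $O(\log n)$ space.
\end{theorem}

The proof of Theorem~\ref{thm:sparsify} has two parts. The first sparsification covers nearly all of every neighborhood. The second covers the remaining vertices.

\subsection{Part One: Coloring Most of Every Neighborhood}

\begin{lemma}\label{lem:first}
Under the assumptions of Theorem~\ref{thm:sparsify}, one can compute a proper partial coloring from the lists in which every vertex $v$ has at most $\gamma d_v/\lambda^2$ uncolored neighbors.
\end{lemma}
\begin{proof}
Shorten each list to $\deg(v)+\lceil\gamma d_v\rceil\le3d_v$ colors. For every $v$, apply Lemma~\ref{lem:groups}(a) with $s=d_v$ to three sets: $L(v)$, $N(v)$, and the neighbors of $v$ of another scale. Let $B$ be the power of two in $[(\lambda/\gamma)^3,2(\lambda/\gamma)^3)$. Then $M_v:=d_v/(PB)$ is a power of two and at least $1$.

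Each group draws a short hash. A vertex or color \emph{matches} $v$ if it lies in the group of $v$ and its hash agrees with that of $v$ on the first $\log M_v$ bits. Let $L'(v)$ be the set of colors in $L(v)$ that match $v$. Let $\deg'(v)$ be the number of neighbors of scale $d_v$ that match $v$. We say that $v$ \emph{fails} unless
\begin{enumerate}
\item $\deg'(v)<|L'(v)|$ and $\deg'(v)\le2B$, and
\item $L'(v)\cap L'(u)=\emptyset$ for every neighbor $u$ of another scale.
\end{enumerate}
Whether $v$ fails depends only on the hash of its own group.

Both $|L'(v)|$ and $\deg'(v)$ are sums of pairwise independent indicators, and
\[
\E|L'(v)|=\frac{|L(v)|\,B}{d_v}\pm\delta B,\qquad \E\deg'(v)\le\frac{\deg(v)\,B}{d_v}+\delta B.
\]
Both means, and hence both variances, are at most $4B$. The first mean exceeds the second by at least $\gamma B/2$. Condition 1 therefore holds if both sums deviate by less than $\gamma B/4$. By Chebyshev's inequality, it is violated with probability at most $128/(\gamma^2B)\le128\gamma/\lambda^3$.

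For condition 2, only neighbors in the group of $v$ matter. At most $2(\gamma/\lambda)^9d_v/P$ of these have another scale. Let $u$ be one of them. At most $4BM_u$ colors of $L(u)$ lie in the group, and each matches both $u$ and $v$ with probability $1/(M_uM_v)$. So condition 2 is violated with probability at most
\[
\frac{2(\gamma/\lambda)^9d_v}{P}\cdot\frac{4B}{M_v}=8(\gamma/\lambda)^9B^2\le\frac{32\gamma}{\lambda^3}.
\]
By Lemma~\ref{lem:groups}(b), we can compute hashes for which each $v$ has at most $160\gamma d_v/\lambda^3+d_v\Delta^{-0.003}\le\gamma d_v/\lambda^2$ failed neighbors.

Now form the \emph{conflict graph} on the vertices that did not fail, keeping the edges of $H$ between matching vertices of equal scale. Any other edge between these vertices has disjoint lists $L'$ at its ends. By condition 1, the conflict graph with lists $L'$ is a list instance of maximum degree at most $2B\le4\lambda^{36}$. We color it by Theorem~\ref{thm:low}.
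\end{proof}

\subsection{Part Two: Coloring from Very Long Lists}

\begin{lemma}\label{lem:second}
Let $\Delta$ be as above, and let $(H,L)$ have maximum degree at most $\Delta$ and colors in $[\Delta+1]$. If $|L(v)|\ge\max(\lambda^2\deg(v),\Delta^{0.09})$ for all $v$, then a proper coloring from the lists can be computed.
\end{lemma}
\begin{proof}
Let $t$ be the power of two in $[4\lambda,8\lambda)$. By Lemma~\ref{lem:conc}(a), we can split the colors into $t$ parts so that every list $L(v)$ has at least $|L(v)|/(2t)$ colors in each part.

In attempt $j\in[t]$, a short hash with seed $\sigma_j$ selects for each vertex one color of its list in part $j$. For uniform $\sigma_j$, the probability that some neighbor of $v$ selects the same color as $v$ is at most $\deg(v)\cdot4t/|L(v)|\le1/2$. This event depends only on $\sigma_j$.

Take $\sigma_1,\dots,\sigma_t$ from Proposition~\ref{prop:walk}. A given vertex collides in all attempts with probability at most $(3/4)^{t-1}<1/n$. So for some seed, every vertex has an attempt without a collision, and it takes its color from the first such attempt. Different attempts use disjoint colors, so the coloring is proper.
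\end{proof}

\subsection{Wrap-Up: Proof of Theorem~\ref{thm:sparsify}}

Apply Lemma~\ref{lem:first} and consider the instance induced by the uncolored vertices. Slack has not decreased, so $v$ has at least $\gamma d_v\ge\Delta^{0.09}$ colors. Its degree is at most $\gamma d_v/\lambda^2$. Lemma~\ref{lem:second} completes the coloring. \qed

\section{A Logspace Algorithm for $(\Delta+1)$ Coloring}\label{sec:main}

We now prove Result~\ref{res:main}.

\begin{theorem}\label{thm:main}
A proper $(\Delta+1)$ coloring of any $n$-vertex graph of maximum degree $\Delta$ can be computed deterministically in $O(\log n)$ space.
\end{theorem}

We may assume that $G$ is $\Delta$-regular. To arrange this, take $2\Delta$ copies of $G$, and join the copies of each vertex $v$ by a $(\Delta-\deg(v))$-regular bipartite circulant graph. This changes $\log n$ by a constant factor, and from now on $n$ refers to the new graph. If $\Delta<\lambda^{10^4}$ we are done by Theorem~\ref{thm:low}, so assume otherwise.

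Take the cores of Lemma~\ref{lem:decomp}. Put $\theta:=\Delta^{0.1}$, and for a core $C$ with leader $w$ define
\[
z_C:=\max(20\zeta(w),\theta)\le20\Delta/K.
\]
We call $C$ \emph{tight} if $z_C=\theta$. By Lemma~\ref{lem:decomp}, a vertex of $C$ has at most $z_C$ neighbors outside $N[w]$, at most $z_C$ non-neighbors in $C$, and at most $z_C$ neighbors in other cores. Any two vertices of $C$ have $\dist\le z_C$.

\begin{mdframed}
\textsf{LogspaceColoring}$(G,\Delta)$:
\begin{enumerate}
\item Color a few vertices so that colors repeat in neighborhoods with many non-edges.
\item Color all vertices outside the cores, using Theorem~\ref{thm:sparsify}.
\item Put aside a clique $Q_C$ in each tight core $C$.
\item Color the rest of each core $C$, except for $O(z_C)$ vertices, by synchronized trials.
\item Color these leftover vertices, using Theorem~\ref{thm:sparsify}.
\item Color the cliques $Q_C$.
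\end{enumerate}
\end{mdframed}

\subsection{Part One: Coloring Outside the Cores}

\begin{lemma}\label{lem:slack}
One can compute a proper partial coloring with the following properties. Every closed neighborhood contains at most $\Delta/50$ colored vertices. Every uncolored $v$ with $\zeta(v)\ge\theta/20$ has slack at least $\zeta(v)/10^5$ in the instance induced by the uncolored vertices.
\end{lemma}
\begin{proof}
Let $p$ be a power of $1/2$ in $[1/(200\Delta),1/(100\Delta)]$. Each vertex $u$ proposes each color $c$ independently with probability $p$; let $t_{uc}$ be the indicator. Vertex $u$ adopts $c$ if it proposes only $c$ and no neighbor proposes $c$. By Lemma~\ref{lem:conc}(b), every closed neighborhood makes at most $\Delta/50$ proposals.

Fix $v$. A \emph{candidate} is a non-edge $\{u,u'\}$ in $N(v)$ together with a color $c$. Its \emph{spoilers} are the variables $t_{xc}$ with $x\in(N(u)\cup N(u')\cup N(v))\setminus\{u,u'\}$, and the variables $t_{uc'},t_{u'c'}$ with $c'\ne c$. There are at most $5\Delta$ spoilers. Summing over the candidates, define
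\[
Y_1:=\sum t_{uc}t_{u'c},\qquad Y_2:=\sum t_{uc}t_{u'c}\cdot(\text{sum of the spoilers}).
\]
If $t_{uc}=t_{u'c}=1$ and all spoilers vanish, then both $u$ and $u'$ adopt $c$. Two such candidates have different colors. So at least $Y_1-Y_2$ colors are repeated in $N(v)$, and the slack of $v$ is at least this number. We have
\[
\E Y_1=\tfrac12\Delta\zeta(v)(\Delta+1)p^2\ge\zeta(v)/80000,\qquad \E Y_2\le5\Delta p\,\E Y_1\le\E Y_1/20.
\]

In $Y_1$, a variable lies in $O(\Delta)$ monomials. In $Y_2$, a variable lies in $O(\Delta^2)$ monomials, and a pair of variables lies in $O(\Delta)$. All coefficients are $O(1)$. Since $p=O(1/\Delta)$, both polynomials have $E'=O(1)$. By Lemma~\ref{lem:conc}(b), each deviates from its mean by $O(\sqrt{\zeta(v)}\,\Delta^{0.002})$, which is $o(\zeta(v))$ when $\zeta(v)\ge\theta/20$. A union bound gives a seed that works for all $v$.
\end{proof}

Consider now the instance induced by the uncolored vertices outside the cores. A vertex that is not dense has slack at least $\Delta/(10^5K)$ by Lemma~\ref{lem:slack}. A dense vertex has at least $0.8\Delta-\Delta/50$ uncolored neighbors in a core, so it has at least this much slack. Give all vertices the same scale, the power of two in $[\Delta,2\Delta)$. Then Theorem~\ref{thm:sparsify} applies with $\gamma=\lambda^{-11}$ and carries out step 2. Afterwards every core still has at least $0.8\Delta$ uncolored vertices.

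\subsection{Part Two: Initial Coloring of the Cores}

Lemma~\ref{lem:slack} promises no slack in a tight core. We create slack there by saving some vertices for last.

\begin{lemma}\label{lem:aside}
One can compute, in each tight core $C$, a clique $Q_C$ of uncolored vertices with $\sqrt\Delta/2\le|Q_C|\le3\sqrt\Delta$, such that there are no edges between different cliques.
\end{lemma}
\begin{proof}
Two uncolored vertices of tight cores \emph{clash} if they are non-adjacent and in the same core, or adjacent and in different cores. Each vertex clashes with at most $2\theta$ others. Sample these vertices with probability $q$, a power of $1/2$ in $[\Delta^{-1/2},2\Delta^{-1/2}]$.

The expected number of sampled vertices in $C$ lies between $0.8\sqrt\Delta$ and $2\sqrt\Delta$. The expected number of sampled clashing pairs that meet $C$ is at most $2\theta\Delta q^2\le8\theta$. Both counts are polynomials with $E'\le1$. By Lemma~\ref{lem:conc}(b), for some seed all these counts are within $o(\sqrt\Delta)$ of their means. Let $Q_C$ consist of the sampled vertices of $C$ that clash with no sampled vertex.
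\end{proof}

At any later time, let $U_C$ be the set of uncolored vertices of $C$ that were not put aside, and let $U:=\bigcup_CU_C$. At the start, $|U_C|\ge\Delta/2$.

\begin{lemma}\label{lem:trial}
One can extend the coloring to part of $U$ so that afterwards, for every core $C$, we have $|U_C|\le100z_C$, and every $u\in U_C$ has at most $642z_C/K$ neighbors in $U\setminus U_C$.
\end{lemma}
\begin{proof}
We run a constant number of \emph{trials}. A core takes part in a trial if $|U_C|>100z_C$.

Fix such a core, with leader $w$, and write $z=z_C$ and $s=|U_C|$. The set $N[w]$ has $\Delta+1$ vertices, of which at least $s$ are uncolored. So at least $s$ colors are absent from $N[w]$; let $\Psi$ be the first $s$ of them. For $u\in U_C$, let $X_u$ be the set of colors of $\Psi$ that appear on $N(u)$, and let $E_u:=N(u)\cap(U\setminus U_C)$. Both sets have size at most $z$. Apply Lemma~\ref{lem:groups}(a) to all pairs $(U_C,s)$, $(\Psi,s)$, $(X_u,z)$ and $(E_u,z)$.

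Each group draws a short hash. Within a group, number the vertices of $U_C$ and the colors of $\Psi$ starting from zero. Let $m\ge s/(2P)$ be the larger of the two counts, and let $r$ be the hash of $w$ modulo $m$. Vertex number $i$ proposes color number $(i+r)\bmod m$, if there is one. A vertex $u$ adopts its proposal unless it lies in $X_u$ or is also proposed by a vertex of $E_u$. Vertices of one core propose distinct colors, so the coloring stays proper.

A vertex \emph{fails} if it stays uncolored, which depends only on the hash of its own group. Leaders of adjacent cores are within distance three in $G$, so their hash values are independent. At most $2\delta s/P$ of the $m$ positions carry no color. Each of $X_u$ and $E_u$ has at most $2z/P$ elements in the group. Hence $u$ fails with probability at most
\[
\frac2m\left(\frac{2\delta s}{P}+\frac{2z}{P}+\frac{2z}{P}\right)\le8\delta+\frac{16z}{s}.
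\]
By Lemma~\ref{lem:groups}(b), we can choose the hashes so that at most $16z+s\Delta^{-0.002}\le\max(32z,s\Delta^{-0.001})$ vertices of $U_C$ remain. After $1000$ trials, therefore, every core has $|U_C|\le100z_C$.

All cores take part in the first trial, where $s\ge\Delta/2$ and $z\le20\Delta/K$. There every vertex fails with probability at most $641/K$. In that trial we also apply Lemma~\ref{lem:groups}(b) to the sets $E_u$. At most $641z/K+z\Delta^{-0.003}\le642z/K$ vertices of each remain, and later trials only shrink these sets.
\end{proof}

\subsection{Part Three: Final Coloring of the Cores}

Consider the instance induced by $U$. Give $u\in U_C$ the scale $d_u$ that is the power of two in $[101z_C,202z_C)$. We check the assumptions of Theorem~\ref{thm:sparsify} with $\gamma=10^{-9}$.
\begin{enumerate}[label=(\roman*)]
\item The degree of $u$ is at most $100z_C+z_C\le d_u$.
\item If $C$ is not tight, then $\zeta(u)\ge\zeta(w)=z_C/20>\theta/20$. By Lemma~\ref{lem:slack}, the slack of $u$ is at least $z_C/(2\cdot10^6)\ge\gamma d_u$. If $C$ is tight, then $u$ has at least $\sqrt\Delta/2-\theta\ge d_u$ neighbors in $Q_C$, and each contributes one to its slack.
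\item Neighbors of another scale lie in other cores. There are at most $642z_C/\lambda^{10}\le(\gamma/\lambda)^9d_u$ of them.
\end{enumerate}
So Theorem~\ref{thm:sparsify} carries out step 5.

Only the cliques $Q_C$ remain, and we can treat them separately. In $Q_C$ every list has at least $|Q_C|$ colors. For $u,u'\in Q_C$, a color available to $u$ but not to $u'$ appears on $N[u']\setminus N[u]$. So there are at most $\theta\le2|Q_C|^{1/5}$ such colors. The following lemma, proved in Section~\ref{sec:clique}, carries out step 6.

\begin{lemma}\label{lem:clique}
Let $N\le n$ be sufficiently large and let $z\le2N^{1/5}$ be a positive integer. Suppose $N$ vertices have lists of size at least $N$, with $|L(u)\setminus L(u')|\le z$ for all $u,u'$. Then one can compute distinct colors for them from their lists.
\end{lemma}

\subsection{Wrap-Up: Proof of Theorem~\ref{thm:main}}

The six steps properly color all vertices from $[\Delta+1]$. Each step is a composition of a constant number of logspace computations. Each of these reads the graph and the current partial coloring, and searches over seeds of $O(\log n)$ bits. Their composition runs in $O(\log n)$ space. \qed

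\subsection{Proof of Lemma~\ref{lem:clique}: Cliques with Similar Lists}\label{sec:clique}

First observe that we can compute distinct representatives of any $r$ sets that each have at least $r^2$ elements. Let a pairwise independent hash pick one element of each set, with each element having probability at most $2/r^2$. The expected number of collisions is less than one, so some seed has none.

Let $\Psi$ consist of $N$ colors from the first list. Every list misses at most $z$ of them. Call a color \emph{common} if it lies in $\Psi$ and in at least $N/2$ lists, and \emph{rare} if it lies in fewer than $\sqrt N$ lists. By counting, at least $N-2z$ colors are common. We match vertices to colors in three steps.

\emph{Rare colors.} Let $\ell$ be the number of colors that are not rare, and put $r:=\max(0,N-\ell)\le2z$. If $r>0$, every list contains a rare color. Map each vertex to its smallest rare color. This map takes at least $\sqrt N\ge r$ values. We assign each of the first $r$ values to its first preimage.

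\emph{Intermediate colors.} Choose $N-r$ colors that are not rare, including all the common ones. At most $2z$ of them are not common. Each of these lies in the lists of at least $\sqrt N-2z\ge(2z)^2$ uncolored vertices. By the observation, we can assign them to distinct vertices.

\emph{Common colors.} The number of uncolored vertices now equals the number of common colors, and it is at least $N-4z$. Number both sets and consider the cyclic shifts matching one to the other. By averaging, some shift has at most $z$ \emph{bad} pairs $(u,c)$, meaning that $c\notin L(u)$.

For a bad pair $(u,c)$, at least $N/2-6z\ge z^2$ pairs $(u',c')$ of this shift are not bad and satisfy $c\in L(u')$ and $c'\in L(u)$. By the observation, we can give the bad pairs distinct partners of this kind. Each bad pair then exchanges colors with its partner. \qed

\section{List Coloring in Polylogarithmic Degree}\label{sec:low}

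It remains to prove Theorem~\ref{thm:low}. We reduce the degree to $\lambda^{1.1}$ by partitioning, then to $\lambda^{0.1}$ by a local algorithm, and then finish greedily. Before each step we shorten every list to $\deg(v)+1$ colors. The following lemma is where a small degree saves space.

\begin{lemma}\label{lem:sim}
Consider a process of $T=O(\lambda/\log\lambda)$ rounds on a graph of maximum degree $\lambda^{O(1)}$, in which each vertex has a state of $O(\log\lambda)$ bits. Suppose the new state of $v$ is found by a logspace procedure that reads the input and queries the previous states of $v$ and its neighbors. Suppose also that, during a query, the procedure needs to keep only the identity of $v$ and $O(\log\lambda)$ further bits. Then the final states can be computed.
\end{lemma}
\begin{proof}
Answer the queries recursively. A stack frame stores the $O(\log\lambda)$ kept bits, the round number, and the position of the queried vertex in the closed neighborhood of $v$. It does not store $v$, which we recover when needed by following these positions from the root of the recursion. The stack takes $O(T\log\lambda)=O(\lambda)$ bits, and all frames share one scratch space of $O(\lambda)$ bits.
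\end{proof}

In our uses of this lemma, a state records a color by its position in the vertex's list. Every update consists of a constant number of nested loops over neighbors, list positions, and elements of fields of size $\lambda^{O(1)}$. The loop counters are all that must be kept during a query.

\subsection{Reducing the Degree to $\lambda^{1.1}$}

\begin{lemma}\label{lem:partition}
Let $\lambda^{1.1}<d\le\lambda^c$. Coloring a list instance of maximum degree $d$ reduces, in logarithmic space, to coloring three list instances one after another. Two have maximum degree at most $d\lambda^{-0.005}$, and the third has maximum degree at most $\lambda^{1.1}$.
\end{lemma}
\begin{proof}
Vertices with at most $\lambda^{1.1}$ colors are left for the third instance. Let $R$ be the power of two in $[\lambda^{0.01},2\lambda^{0.01})$. Give every color and every other vertex a uniform label in $[R]$. Independently, \emph{postpone} each of these vertices with probability $1/R$.

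Consider a vertex with $\ell>\lambda^{1.1}$ colors, and hence fewer than $\ell$ neighbors. By Lemma~\ref{lem:conc}(a) with $D=\lambda$, counts over its list or its neighborhood deviate by at most $\sqrt{\ell\lambda}\,\lambda^{0.001}\le\ell\lambda^{-0.04}$. So for some seed, every such vertex has:
\begin{itemize}
\item at least $\ell/R-\ell\lambda^{-0.04}$ colors of each label;
\item at most $\ell/R-\ell/R^2+\ell\lambda^{-0.04}$ non-postponed neighbors of each label;
\item at most $\ell/R+\ell\lambda^{-0.04}$ postponed neighbors.
\end{itemize}
The first quantity exceeds the second. So the non-postponed labeled vertices, restricted to colors and neighbors of their own label, form a list instance. This is the first instance, and the second is induced by the postponed vertices. As $\ell\le d+1$, both have the claimed degree.
\end{proof}

\subsection{Reducing the Degree to $\lambda^{0.1}$}

\begin{lemma}\label{lem:local}
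Let $\lambda^{0.1}\le d\le\lambda^{1.1}$. Given a list instance of maximum degree at most $d$, one can compute a proper partial coloring whose uncolored vertices induce maximum degree less than $\ell:=d^{0.9}$.
\end{lemma}
\begin{proof}
Let $p$ be a prime in $[d^{0.6},2d^{0.6}]$. We map the colors into the plane $\F_p^2$, split the vertices into classes with few internal out-neighbors, and color one class at a time along curves in the plane.

\emph{Hashing the colors.} Fix a subset of $\F_p^2$ whose size is a power of two and at least $p^2/2$. Let $s:=\lceil\ell/2\rceil$. A map $h$ from the colors into this subset is \emph{bad} for $v$ if at least $s$ colors of $L(v)$ have the same image as a smaller color of $L(v)$. A witness for this consists of $s$ colors, each with a smaller partner. For a uniform map, the probabilities of the witnesses sum to at most
\[
\binom{d+1}{s}\left(\frac{2(d+1)}{p^2}\right)^{s}\le\big(O(d^{-0.1})\big)^s\le\lambda^{-0.005s}.
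\]
Take $t:=\lceil400\lambda/(s\log\lambda)\rceil$ independent maps $h_1,\dots,h_t$. The probabilities of the joint witnesses that all are bad for $v$ sum to at most $n^{-2}$.

Since $s\le\lambda^{0.99}$, we have $st=O(\lambda/\log\lambda)$. So there are $n^{O(1)}$ joint witnesses, each depending on $O(\lambda)$ bits. By Proposition~\ref{prop:gen}, we can compute maps such that every $v$ has an index $j(v)$ with $h_{j(v)}$ not bad for $v$. Any $\ell$ or more colors of $L(v)$ then have at least $\ell/2$ distinct images under $h_{j(v)}$.

\emph{Forming classes.} There are $\lambda^{O(1)}$ vertex names. Fix a constant $r$ such that their number is less than $d^{0.6r}$. Put $\beta:=\lfloor\ell/(4rp)\rfloor=\Theta(d^{0.3})$, and choose a prime $q=\Theta(d^{0.7})$ with $q>2rd/\beta$. Encode the name of $v$ injectively by a polynomial $f_v$ over $\F_p$, and also by a polynomial $g_v$ over $\F_q$. Both are nonzero, have degree at most $r$, and have constant term zero.

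We run one round for each $i\in\F_q$. An undecided vertex $v$ counts the neighbors that have already joined class $g_v(i)$, together with the undecided neighbors $u$ with $g_u(i)=g_v(i)$. If the count is at most $\beta$, then $v$ joins class $g_v(i)$.

A fixed neighbor is counted at most $r$ times while undecided, as $g_u-g_v\ne0$. It is counted at most $r$ times afterwards, as $g_v$ is not constant. The counts thus total at most $2rd<q\beta$, and every vertex joins a class. The \emph{out-neighbors} of $v$ are its neighbors in the same class that joined no later than $v$. There are at most $\beta$ of them.

\emph{Coloring.} We go through the $tq$ pairs of an index and a class, in order. In the step for a pair, a vertex $v$ with this index and class takes part if at least $\ell$ of its colors are still available. The $p$ curves
\[
\Gamma_{v,a}:=\{(x,f_v(x)+a):x\in\F_p\},\qquad a\in\F_p,
\]
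partition the plane. So $v$ can choose one that contains at least $\ell/(2p)$ images of its available colors. The curves chosen by its participating out-neighbors meet this curve in at most $r\beta\le\ell/(4p)$ points altogether. Vertex $v$ takes an available color whose image lies on its own curve and on none of theirs.

Of two adjacent participants, one is an out-neighbor of the other. Their colors therefore have different images, and the coloring is proper. A vertex that stays uncolored has fewer than $\ell$ available colors, and hence fewer than $\ell$ uncolored neighbors.

The number of rounds is $O(tq)=O(\lambda d^{-0.2})=O(\lambda^{0.98})$, so Lemma~\ref{lem:sim} applies.
\end{proof}

\subsection{Wrap-Up: Proof of Theorem~\ref{thm:low}}

Applying Lemma~\ref{lem:partition} recursively, to constant depth, leaves a constant number of instances of maximum degree at most $\lambda^{1.1}$. For each of them, $23$ applications of Lemma~\ref{lem:local} bring the degree below $\lambda^{0.1}$.

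We finish with one step of Linial's color reduction~\cite{Linial92}. Let $p$ be a prime in $[\lambda^{0.2},2\lambda^{0.2}]$, and encode the names by distinct polynomials $f_v$ of constant degree over $\F_p$. Each $v$ has a point $x$ at which $f_v$ differs from the polynomials of all its neighbors, and we assign $v$ to the class $(x,f_v(x))$ for the least such $x$. The classes are independent sets, and there are at most $4\lambda^{0.4}$ of them. We color them greedily, one per round, and Lemma~\ref{lem:sim} computes the result. \qed

\end{document}
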